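\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\renewcommand\H{{\mathbf{H}}}
\renewcommand\S{{\mathcal{S}}}
\newcommand\M{{\mathcal{M}}}
\newcommand\A{{\mathcal{A}}}
\newcommand\B{{\mathcal{B}}}
\newcommand\D{{\mathcal{D}}}
\newcommand\E{{\mathrm{E}}}
\newcommand\II{{\mathrm{II}}}
\newcommand\Ev{{\operatorname{Ev}}}
\newcommand\Sm{{\operatorname{Sm}}}
\newcommand\loc{{\operatorname{loc}}}
\newcommand\dist{{\operatorname{dist}}}
\newcommand\eps{{\varepsilon}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Unconditional uniqueness of wave maps]{Unconditional uniqueness of large data wave maps in the energy class}
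\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite energy weak wave map from $\R^{1+2}$ to a hyperbolic space $\H^m$ is determined by its initial data. No smallness, strong continuity, energy inequality or spacetime bound is assumed. For an arbitrary compact target, we prove uniqueness among the weak solutions whose upward energy jumps are smaller than the least energy of a harmonic sphere. This threshold is sharp for $S^2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The energy class}

Let $\M\subset\R^d$ be a smooth compact submanifold without boundary. Hyperbolic targets will be treated through their compact quotients. By \emph{finite energy data} we mean a pair $\Phi=(\phi_0,\phi_1)$ with $\phi_0:\R^2\to\M$, $\phi_1(x)\in T_{\phi_0(x)}\M$, and
$$\partial\Phi=(\partial_0\Phi,\partial_1\Phi,\partial_2\Phi):=(\phi_1,\partial_1\phi_0,\partial_2\phi_0)\in L^2(\R^2).$$
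We write
$$\E(\Phi;V):=\frac12\int_V|\partial\Phi|^2\,dx,\qquad \E(\Phi):=\E(\Phi;\R^2).$$
The data are \emph{classical} if they are smooth and $\partial\Phi$ has compact support. The set of classical data is denoted $\S$. Let $\E_*\in(0,+\infty]$ be the least energy of a non-constant finite energy harmonic map $\R^2\to\M$, with $\E_*=+\infty$ if there is none. For instance $\E_*=4\pi$ for $S^2$, and $\E_*=+\infty$ if $\M$ has non-positive curvature.

\subsection{Wave maps}

The wave maps equation is
\begin{equation}\label{wm}
\Box\phi=\II(\phi)(\partial^\alpha\phi,\partial_\alpha\phi),
\end{equation}
where $\Box=\partial^\alpha\partial_\alpha=-\partial_t^2+\Delta$ and $\II$ is the second fundamental form of $\M$. A \emph{weak wave map} on a time interval $I$ is a distributional solution $\phi:I\times\R^2\to\M$ whose spacetime gradient $\partial\phi$ lies in $L^\infty_tL^2_x$ on compact subintervals of $I$. The equation bounds $\partial_t^2\phi$ in $L^\infty_t(H^{-1}_x+L^1_x)$. Hence $\phi[t]:=(\phi(t),\partial_t\phi(t))$ is well defined as finite energy data for every $t\in I$. It is \emph{weakly continuous}: $\phi(t)$ is continuous in $L^2_\loc$, and $\partial\phi(t)$ is weakly continuous in $L^2$.

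In \cite{tao5}, Tao proved large data local well-posedness in the energy class for the target $\H^m$. His solutions are by construction limits of classical solutions, and they are unique as such limits. For compact targets, solutions of this kind were constructed by Tataru \cite{tataru}, following \cite{tao2}. We call them \emph{strong solutions}, and recall their properties in Theorem \ref{strong}. Global results were then obtained by Tao \cite{tao7} for $\H^m$, by Krieger and Schlag \cite{ks} for $\H^2$, and by Sterbenz and Tataru \cite{st1}, \cite{st2} for compact targets and energies below $\E_*$.

These results do not say whether other weak wave maps have the same data. For example, they do not identify the global weak solutions of Shatah \cite{shatah} and M\"uller and Struwe \cite{ms}. Struwe \cite{struwe} showed that a weak solution obeying the energy inequality agrees with a \emph{smooth} solution that has the same data. Masmoudi and Planchon \cite{mp} proved unconditional uniqueness at the critical regularity in four or more space dimensions, and raised the two-dimensional problem. It is recorded as open in \cite{gms}, even under the energy inequality. Uniqueness is known to fail below the energy class \cite{dg}, and in the energy class in three space dimensions \cite{widmayer}.

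Our main result settles the two-dimensional problem.

\begin{theorem}[Existence and uniqueness of weak wave maps]\label{main}
For any finite energy data $\Phi$, there is exactly one weak wave map $\phi$ on $[0,+\infty)$ with $\phi[0]=\Phi$ such that
\begin{equation}\label{jump}
\limsup_{t'\downarrow t}\E(\phi[t'])<\E(\phi[t])+\E_*
\end{equation}
for all $t\geq0$. It has the following properties.
\begin{itemize}
\item[(i)] (Structure) There are times $0=T_0<\dots<T_n<T_{n+1}=+\infty$, with $n\geq0$, such that on each $[T_i,T_{i+1})$ the map $\phi$ is the maximal forward strong solution with data $\phi[T_i]$.
\item[(ii)] (Energy) The energy is constant on each $[T_i,T_{i+1})$, and drops by at least $\E_*$ at each of $T_1,\dots,T_n$.
\item[(iii)] (Local uniqueness) Any weak wave map on an interval $[0,T]$ with data $\Phi$ that obeys \eqref{jump} for $0\leq t<T$ is a restriction of $\phi$.
\end{itemize}
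\end{theorem}

The new assertion is uniqueness; existence follows quickly from \cite{st2}. Note that \eqref{jump} is no restriction when $\E_*=+\infty$.

\begin{corollary}[Weak solutions are strong]\label{cor}
Let $\phi$ be a weak wave map on $[0,T]$.
\begin{itemize}
\item[(i)] If $\partial\phi\in C_tL^2_x$, then $\phi$ is a strong solution.
\item[(ii)] If $\sup_t\E(\phi[t])<\E_*$, then $\phi$ is a strong solution.
\item[(iii)] If $\E(\phi[t])\leq\E(\phi[0])$ for all $t$, then $\phi$ agrees with the strong solution with data $\phi[0]$ for as long as the latter exists.
\end{itemize}
\end{corollary}

\begin{proof}
In cases (i) and (ii), \eqref{jump} holds and no drop of size $\E_*$ is possible. For (iii), suppose the two solutions agree on $[0,t_1]$, where $t_1<T$ is in the lifespan of the strong solution. Then $\E(\phi[t_1])=\E(\phi[0])$. By weak lower semicontinuity, $\E(\phi[t])>\E(\phi[0])-\E_*$ for $t$ near $t_1$. So \eqref{jump} holds near $t_1$, and the solutions agree beyond $t_1$. The set of times at which they agree is closed, and the claim follows.
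\end{proof}

We now return to the setting of \cite{tao5}. View $\H^m$ as the unit ball with the hyperbolic metric, and measure energy in that metric. A weak wave map into $\H^m$ on $[0,T)$ with data $(\phi_0,\phi_1)$ is an $H^1_\loc$ map with trace $\phi_0$ at $t=0$, with energy locally bounded in time, such that
\begin{equation}\label{intrinsic}
\iint\langle\partial^\alpha\phi,(\phi^*\nabla)_\alpha(\chi X(\phi))\rangle\,dx\,dt=\int\langle\phi_1,\chi(0)X(\phi_0)\rangle\,dx
\end{equation}
for all $\chi\in C^\infty_c([0,T)\times\R^2)$ and all smooth compactly supported vector fields $X$ on $\H^m$.

\begin{corollary}[Hyperbolic targets]\label{hyp}
For any finite energy data with values in $\H^m$ and any $0<T\leq+\infty$, there is exactly one weak wave map into $\H^m$ on $[0,T)$ with those data. It conserves energy.
\end{corollary}

\begin{proof}
Let $\M$ be a compact quotient of $\H^m$ (see \cite{borel}), so that $\E_*=+\infty$. By dominated convergence, \eqref{intrinsic} extends to bounded vector fields with bounded covariant derivative, and so to lifts of vector fields on $\M$. Testing with the tangential parts of constant vectors in $\R^d$, we see that the projection of $\phi$ solves \eqref{wm}. By Corollary \ref{cor}(ii), it is the strong solution. For almost every $x$, the path $t\mapsto\phi(t,x)$ is continuous in $\H^m$, so it is determined by its projection and by $\phi_0(x)$. This gives uniqueness and conservation of energy.

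For existence, lift the strong solution to $\H^m$. This is possible because $H^1$ maps on simply connected domains lift to the universal cover, uniquely up to a deck transformation \cite{bc}.
\end{proof}

\begin{remark}[Sharpness]
For $\M=S^2$, Rapha\"el and Rodnianski \cite{rr} constructed solutions that blow up in finite time and lose energy exactly $\E_*$ in the weak limit. Reversing time at the blowup time gives a weak wave map which is not the strong solution with its data, and for which equality holds in \eqref{jump} at $t=0$. So the inequality in \eqref{jump} must be strict. Blowup occurs at energies arbitrarily close to $\E_*$ \cite{kst}, so the constant in Corollary \ref{cor}(ii) cannot be increased either.
\end{remark}

\begin{remark}
Condition \eqref{jump} is modelled on the theory of the harmonic map heat flow. There Freire \cite{freire} proved uniqueness for non-increasing energy, and the criterion on upward jumps was proposed by Topping \cite{topping} and studied by Rupflin \cite{rupflin}.
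\end{remark}

\begin{remark}[The method]
A weak wave map of small energy $\eps^2$ is a limit of smooth maps which solve \eqref{wm} up to errors that are small in $L^1_{t,x}$. Stability under such errors is dual to an $L^\infty$ bound for the linearised equation, which the usual estimates just fail to give. We therefore interrupt the flow by smoothing operators, so that only $O(L)$ dyadic frequencies are active on any given time scale. If $b$ is the $\ell^1$ size of the map at those frequencies, one stage amplifies linearised solutions by $\exp(O(b^2))$. The square comes from the geometry. It makes the total amplification $\exp(O(1+L\eps^2))$, however many stages there are. The smoothing introduces a total error which is exponentially small in $L$, and we let $L\to\infty$.

This balance is reminiscent of Yudovich's uniqueness proof for the Euler equations \cite{yudovich}. Comparing a weak solution with exact solutions restarted along it is a standard device; see for instance Bressan \cite{bressan}.
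\end{remark}

\subsection{Organisation of the paper}

Section \ref{notation-sec} contains notation and the facts we use about strong solutions. In Section \ref{reduce-sec} we reduce Theorem \ref{main} to an \emph{a priori} estimate for smooth maps (Theorem \ref{apriori}). In Section \ref{grad-sec} we introduce the smoothing operator and state an estimate for a single stage (Theorem \ref{step}). Section \ref{iter-sec} iterates this estimate to prove Theorem \ref{apriori}. Theorem \ref{step} is proved in Sections \ref{sm-sec}--\ref{flow-sec}, using the function spaces of \cite{st1}.

\section{Notation and basic estimates}\label{notation-sec}

\subsection{Constants}

All implied constants may depend on $\M$. The small exponents $\delta_0$ and $\delta\leq1$ come from Theorems \ref{strong} and \ref{func}. We put $\sigma:=\delta/8$, and may assume that $\delta_0\leq\sigma/2$. The constant $\eps>0$ is sufficiently small depending on $\M$, and
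$$\S_\eps:=\{\Phi\in\S:\E(\Phi)\leq\eps^2\}.$$
We also use an exponent $0<\gamma\leq\delta_0/2$. \emph{Implied constants never depend on $\eps$ or $\gamma$.}

\subsection{The target}

Let $\pi$ be the nearest point projection onto $\M$, and let $\Pi(q)$ be the orthogonal projection onto $T_{\pi(q)}\M$. These are defined near $\M$. We set $\II(X,Y):=\II(\Pi X,\Pi Y)$ for general vectors, and extend $\pi,\Pi,\II$ to smooth compactly supported functions on $\R^d$. Near $\M$ we have $\pi(q)=q-\frac12\nabla\dist(q,\M)^2$. So $\pi'(q)$ is symmetric there, and its norm is at most $1+O(\dist(q,\M))$. On $\M$ we have $\pi'=\Pi$, and for tangent vectors $X,Y$,
\begin{equation}\label{geom}
\pi''[X]=\Pi'[X],\qquad \Pi'[X]Y=\II(X,Y),\qquad \Pi\,\Pi'[X]\,\Pi=0.
\end{equation}

\subsection{Fixed-time function spaces}

Let $P_k$, $k\in\Z$, be the Littlewood-Paley projections in $x$. We write $f_k=P_kf$ and $f_{<k}=P_{<k}f$ when this cannot be confused with the components of a pair. Fix a smooth radial probability density $\eta$ supported in the unit disc, and let $K_r$ be convolution with $r^{-2}\eta(\cdot/r)$. For smooth functions that are constant outside a compact set, define
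\begin{align*}
\|f\|_\A&:=\|f\|_{L^\infty}+\|\nabla f\|_{L^2},&\|f\|_{\A_0}&:=\|f\|_\A+\|f\|_{L^4},\\
\|g\|_\B&:=\sum_k2^{\gamma k}\|P_kg\|_{L^2},&\|g\|_{\B_0}&:=\|g\|_\B+\|g\|_{L^2}.
\end{align*}
The last two norms are only applied to compactly supported functions.

\begin{lemma}[Products and differences]\label{basic}
We have
\begin{gather}
\|P_k(fg)\|_{L^2}\lesssim\|f\|_\A\sum_j2^{-|k-j|}\|P_jg\|_{L^2},\qquad \|fg\|_\B\lesssim\|f\|_\A\|g\|_\B,\label{p1}\\
\|fg\|_{\B_0}\lesssim\|f\|_{\A_0}\|g\|_\B,\qquad\|f\tilde f\|_{\A_0}\lesssim\|f\|_\A\|\tilde f\|_{\A_0}.\label{p2}
\end{gather}
For $|z|\leq2$, $0<r\leq1$ and $t,t'\in[0,1]$ we have
\begin{gather}
\|f(\cdot-z)-f\|_{\A_0}+\|K_rf-f\|_{\A_0}+\|\nabla K_1f\|_{\A_0}\lesssim\|\nabla f\|_\B,\label{p3}\\
\|f(t)-f(t')\|_{\A_0}\lesssim\sup_{0\leq s\leq1}\|\partial f(s)\|_\B.\label{p4}
\end{gather}
\end{lemma}

\begin{proof}
To bound $P_k(fg_j)$, put $f$ in $L^\infty$ if $|j-k|\leq5$. Otherwise only frequencies of $f$ comparable to $2^{\max(j,k)}$ contribute, and Bernstein's inequality gives \eqref{p1}. The first part of \eqref{p2} follows from \eqref{p1} and the bound $\|g_{>0}\|_{L^2}+\|g_{\leq0}\|_{L^4}\lesssim\|g\|_\B$. The second part is the Leibniz rule.

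By Bernstein's inequality, if $\|P_kF\|_{L^2}\leq\min(1,2^{-k})a_k$ and $F\in L^2$, then $\|F\|_{\A_0}\lesssim\sum_k2^{\gamma k}a_k$. This gives \eqref{p3}. It also gives \eqref{p4}, on integrating $\partial_tf_k$ in time when $k\leq0$.
\end{proof}

\subsection{Strong solutions}

By strong solutions we mean the finite energy wave maps of \cite[Definition 1.2]{st1}. We use the following known facts. Parts (i)--(iii) are the theorem of \cite{tataru} together with its local form; see \cite[Theorem 1.1]{st1}, \cite[Theorem 1.1]{st2} and the discussion following them. Part (iv) is contained in \cite[Theorem 4.1]{st1}, and part (v) is \cite[Corollary 1.4]{st2}.

\begin{theorem}[Strong solutions]\label{strong}
There is $\eps_0>0$ such that the following hold.
\begin{itemize}
\item[(i)] Classical data of energy at most $\eps_0^2$ have a global classical solution.
\item[(ii)] Any finite energy data at time $t_0$ have a unique maximal strong solution $\phi$. It is a weak wave map with $\partial\phi\in C_tL^2_x$. It obeys conservation of energy, finite speed of propagation, and
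\begin{equation}\label{locen}
\E(\phi[t];B(x,R-|t-t'|))\leq\E(\phi[t'];B(x,R)).
\end{equation}
If $\sup_x\E(\phi[t_0];B(x,R))\leq\eps_0^2$, it exists for $|t-t_0|\leq R/2$.
\item[(iii)] Let $\phi$ be a strong solution, and let $\psi_n$ be classical solutions of energy at most $\eps_0^2$ with $\psi_n[t_0]\to\phi[t_0]$ in $H^1\times L^2(B(x,4))$. Then $\psi_n(t)\to\phi(t)$ in $L^2(B(x,1))$ for all $t$ in the lifespan of $\phi$ with $|t-t_0|\leq1$.
\item[(iv)] A classical solution of energy at most $\eps_0^2$ obeys, for all $t,t'$,
\begin{equation}\label{env}
\|P_k\partial\phi(t)\|_{L^2}\lesssim\sum_j2^{-\delta_0|j-k|}\|P_j\partial\phi(t')\|_{L^2}.
\end{equation}
\item[(v)] Strong solutions of energy less than $\E_*$ are global.
\end{itemize}
\end{theorem}

\begin{lemma}[Energy drop]\label{drop}
Let $\phi$ be a strong solution whose maximal lifespan has a finite endpoint $T$. Then $\phi[t]$ has a weak limit $\phi[T]$ as $t\to T$, and $\E(\phi[T])\leq\E(\phi)-\E_*$.
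\end{lemma}

\begin{proof}
The weak limit exists by the equation. Suppose that $\E(\phi)-\E(\phi[T])<\E_*$. Take $t_n\to T$ along which the energy densities converge vaguely to a measure $\mu$. This measure has mass at most $\E(\phi)$, and it dominates the energy density of $\phi[T]$. So each of its atoms has mass less than $\E_*$.

Fix $x_0$. As $r\to0$, the $\mu$-measure of $\{r\leq|x-x_0|\leq2r\}$ tends to zero. For $r$ small and $n$ large, this annulus therefore contains a circle on which $\int|\partial_\theta\phi(t_n)|^2d\theta$ is as small as we please. Outside that circle, interpolate linearly to a constant across an annulus of ratio $2$, apply $\pi$, and set the velocity to zero. This gives data of energy less than $\E_*$ that agree with $\phi[t_n]$ on $B(x_0,r)$. We may take $|T-t_n|<r/2$. By Theorem \ref{strong}(v) and finite speed of propagation, $\partial\phi(t)$ converges in $L^2(B(x_0,r/2))$ as $t\to T$.

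By \eqref{locen} and conservation of energy, no energy escapes to spatial infinity. So $\partial\phi(t)$ converges in $L^2(\R^2)$. The lifespan bound in Theorem \ref{strong}(ii) now continues $\phi$ past $T$, a contradiction.
\end{proof}

\section{Reduction to an a priori estimate}\label{reduce-sec}

For a smooth map $\phi$ into $\M$, write $\tau(\phi):=\Box\phi-\II(\phi)(\partial^\alpha\phi,\partial_\alpha\phi)$. We shall deduce Theorem \ref{main} from the following estimate.

\begin{theorem}[Stability under $L^1$ errors]\label{apriori}
Let $0<T\leq1$. Let $\phi:[0,T]\times\overline{B(0,5)}\to\M$ be smooth, with $\E(\phi[t];B(0,5))\leq\eps^2/3$ for all $t$. Then there is a classical wave map $\psi$ of energy at most $\eps^2$, with $\psi[0]=\phi[0]$ on $B(0,4)$, such that
$$\Big|\int\chi\cdot(\phi(T)-\psi(T))\,dx\Big|\lesssim_\chi\|\tau(\phi)\|_{L^1([0,T]\times B(0,4))}^{1/2}$$
for all $\chi\in C^\infty_c(B(0,1);\R^d)$.
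\end{theorem}

We assume this theorem for the rest of the section.

\begin{proposition}[Weak solutions without concentration]\label{small}
There is $\eps_1>0$ with the following property. If $\phi$ is a weak wave map on $[t_1,t_2]$, and $\sup_{t,x}\E(\phi[t];B(x,R))\leq\eps_1^2$ for some $R>0$, then $\phi$ is a strong solution on $[t_1,t_2]$.
\end{proposition}

\begin{proof}
Rescale so that $R=10$. Let $q_n$ be a spacetime mollification of $\phi$ at scale $1/n$. By Poincar\'e's inequality, $\dist(q_n,\M)\lesssim\eps_1$. So $\phi_n:=\pi(q_n)$ is smooth, with energy $O(\eps_1^2)$ on each ball of radius $5$. Also $\phi_n\to\phi$ in $H^1_\loc((t_1,t_2)\times\R^2)$. The function $\Box\phi$ is integrable and normal to $\M$, so
$$\Box\phi_n=\pi'(q_n)\Box q_n+\pi''(q_n)[\partial^\alpha q_n]\partial_\alpha q_n\to\II(\phi)(\partial^\alpha\phi,\partial_\alpha\phi)$$
in $L^1_\loc$. Thus $\tau(\phi_n)\to0$ in $L^1_\loc$. After passing to a subsequence, $\phi_n[t]\to\phi[t]$ in $H^1_\loc\times L^2_\loc$ for almost every $t$. Call such times typical.

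Let $t$ be typical. The strong solution $\psi^t$ with $\psi^t[t]=\phi[t]$ exists on $[t-5,t+5]$. Let $t'\in(t,t+1]$ be typical. Apply Theorem \ref{apriori} to $\phi_n$ on $[t,t']$ and on balls with arbitrary centre, and pass to the limit using Theorem \ref{strong}(iii). We obtain $\phi(t')=\psi^t(t')$. By weak continuity, $\phi[\cdot]=\psi^t[\cdot]$ on $[t,t+1]\cap[t_1,t_2]$.

Uniqueness of strong solutions now shows that $\psi^t$ does not depend on the typical time $t$. This single strong solution agrees with $\phi$ on $(t_1,t_2]$, and hence on $[t_1,t_2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Run the strong solution from $\Phi$, and restart it from the weak limit whenever its lifespan ends. By Lemma \ref{drop} there are only finitely many restarts. The resulting map is weakly continuous, so it is a weak wave map. It obeys \eqref{jump}, (i) and (ii). Denote its data at time $t\geq0$ by $\Ev_t\Phi$. By construction $\Ev_{t+t'}=\Ev_t\Ev_{t'}$.

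It remains to prove (iii). Let $\phi$ be a weak wave map on $[0,T]$ obeying \eqref{jump}. Call an interval \emph{good} if $\phi[t']=\Ev_{t'-t}\phi[t]$ for all $t\leq t'$ in it. The union of two intersecting good intervals is good.

We claim that the closure of a good interval $(t_-,t_+)$ is good. At $t_+$ this follows from weak continuity. Since the energy is bounded, the interval contains only finitely many restarts, so $\phi$ is strong on some $(t_-,t']$. By Lemma \ref{drop} and \eqref{jump}, the time $t_-$ is not an endpoint of the lifespan of this strong solution. The claim follows.

Let $\Sigma$ be the relatively closed set of times in $(0,T)$ with no good neighbourhood. Each component of $(0,T)\setminus\Sigma$ has good closure. In particular $\Sigma$ has no isolated points, and it suffices to show that $\Sigma$ is empty.

Suppose it is not. The sets
$$\{t\in\Sigma:\sup_x\E(\phi[t];B(x,2/n))\leq\eps_1^2\},\qquad n\geq1,$$
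cover $\Sigma$, and they are relatively closed by weak lower semicontinuity. By Baire's theorem, there are $n$ and points $t_1<t_2<t_3\leq t_1+1/n$ of $\Sigma$ such that the $n$th set contains $\Sigma\cap[t_1,t_3]$. Any other $t\in[t_1,t_3]$ lies in a good closed interval whose left endpoint is in $\Sigma\cap[t_1,t_3]$. By Theorem \ref{strong}(ii), it follows that
$$\sup_x\E(\phi[t];B(x,1/n))\leq\eps_1^2\quad\hbox{for all }t\in[t_1,t_3].$$
Proposition \ref{small} shows that $[t_1,t_3]$ is good. This contradicts $t_2\in\Sigma$.
\end{proof}

We are left with Theorem \ref{apriori}. From now on all maps are smooth.

\section{The smoothing operator and gradients}\label{grad-sec}

\subsection{Smoothing}

Let $\Psi=(\psi_0,\psi_1)\in\S_\eps$ and $r>0$, and put $q:=K_r\psi_0$. By Poincar\'e's inequality, $\dist(q,\M)\lesssim\eps$. So we may define
$$\Sm_r\Psi:=(\pi(q),\pi'(q)K_r\psi_1)\in\S.$$
Mollification followed by projection goes back to Schoen and Uhlenbeck \cite{su}, and is used for wave maps in \cite{tataru}, \cite{st1}. Since $\partial\Sm_r\Psi=\pi'(q)K_r\partial\Psi$, the estimate \eqref{p1} gives
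\begin{equation}\label{smenv}
\|P_k\partial\Sm_r\Psi\|_{L^2}\lesssim\sum_j2^{-|k-j|}\min(1,(2^jr)^{-1})\|P_j\partial\Psi\|_{L^2}.
\end{equation}

\begin{lemma}[Dissipation]\label{diss}
Let $\D_r(\Psi):=\int\min(1,r^2|\xi|^2)|\widehat{\partial\Psi}(\xi)|^2d\xi$. Then
$$\|\partial\Psi-\partial\Sm_r\Psi\|_{L^2}^2\lesssim\D_r(\Psi)\lesssim\E(\Psi)-\E(\Sm_r\Psi).$$
In particular $\Sm_r$ maps $\S_\eps$ to itself.
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and drop the subscript. By Plancherel's theorem,
$$\|q-\psi_0\|_{L^2}+\|(1-K)\partial\Psi\|_{L^2}+\|\nabla K\partial\Psi\|_{L^2}\lesssim\D^{1/2}.$$
The first inequality follows from this, the bound $\|K\partial\Psi\|_{L^\infty}\lesssim\eps$, and the identity
$$\partial\Psi-\partial\Sm\Psi=\pi'(\psi_0)(1-K)\partial\Psi+(\pi'(\psi_0)-\pi'(q))K\partial\Psi.$$
For the second, note that $1-|\hat\eta(\xi)|^2\gtrsim\min(1,|\xi|^2)$, with the normalisation $\hat\eta(0)=1$. Also $\|K\partial\Psi\|_{L^4}^2\lesssim\eps\D^{1/2}$ by the Gagliardo-Nirenberg inequality. Hence, for some $c>0$,
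\begin{align*}
\|\partial\Sm\Psi\|_{L^2}^2&\leq\|K\partial\Psi\|_{L^2}^2+C\|q-\psi_0\|_{L^2}\|K\partial\Psi\|_{L^4}^2\\
&\leq\|\partial\Psi\|_{L^2}^2-(c-C\eps)\D.\qedhere
\end{align*}
\end{proof}

\subsection{Tangent vectors}

A \emph{tangent vector} at $\Phi\in\S$ is the derivative $U=(u_0,u_1)$ of a smooth curve in $\S$ through $\Phi$, with $\partial\Phi$ supported in a fixed compact set along the curve. Write $\Pi=\Pi(\phi_0)$ and
$$\partial U:=(u_1,\nabla u_0),\qquad DU:=\Pi\,\partial U,\qquad|U|:=\max(\|u_0\|_{L^\infty},\|DU\|_{L^2}).$$
Differentiating the constraints and using \eqref{geom} gives
\begin{equation}\label{tang}
u_0=\Pi u_0,\qquad\partial_\alpha U=D_\alpha U+\Pi'(\phi_0)[\partial_\alpha\Phi]u_0.
\end{equation}
Conversely, any smooth compactly supported tangent fields $u_0$ and $D_0U$ determine a tangent vector. For $\Phi\in\S_\eps$ we obtain from \eqref{tang} and \eqref{p1} that
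\begin{equation}\label{extr}
\|u_0\|_\A+\|\partial U\|_{L^2}\lesssim|U|,\qquad\|\partial U\|_\B\lesssim\|DU\|_\B+|U|\,\|\partial\Phi\|_\B.
\end{equation}

We use the symplectic form
$$\omega(U,V):=\int u_0\cdot v_1-u_1\cdot v_0\,dx.$$
For tangent vectors at the same point, it equals $\int u_0\cdot D_0V-D_0U\cdot v_0\,dx$. A compactly supported tangent vector $U$ is the \emph{gradient} of a functional $F$ at $\Phi$ if $dF(\Phi)V=\omega(U,V)$ for all tangent vectors $V$. If $F$ has gradient $U$ at $\mathcal T\Phi$, then $F\circ\mathcal T$ has gradient $\mathcal T^*U$ at $\Phi$, where the \emph{pullback} is defined by
$$\omega(\mathcal T^*U,V)=\omega(U,d\mathcal T(\Phi)V).$$
We compute the pullback for our two operators.

\subsection{Pullback by the flow}

On $\S_\eps$, the map $\Ev_t$ is the classical flow, which depends smoothly on parameters. Its differential is given by \emph{Jacobi fields}, that is, by tangent vector fields $u$ along the wave map $\phi$ that solve
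\begin{equation}\label{jacobi}
\Box u=2\II(\phi)(\partial^\alpha\phi,\partial_\alpha u)+\II'(\phi)[u](\partial^\alpha\phi,\partial_\alpha\phi).
\end{equation}
For a normal vector field $\nu$ on $\M$, the expression $v\cdot\nu'[u]$ is symmetric in tangent vectors $u,v$. Since $\II$ takes normal values, any two Jacobi fields obey $v\cdot\Box u=u\cdot\Box v$. So $\omega(u[t],v[t])$ is conserved, and $\Ev_t^*U=u[0]$, where $u$ is the Jacobi field with $u[t]=U$. This pullback enlarges supports by at most $t$.

\subsection{Pullback by smoothing}

Let $U$ be tangent at $\Sm_r\Psi$, and put
\begin{equation}\label{Wdef}
W=(w_0,w_1):=\big(\pi'(q)u_0,\ \pi'(q)u_1-\pi''(q)[K_r\psi_1]u_0\big).
\end{equation}
If the pair $K_r\Psi$ varies in a direction $V$, then $\Sm_r\Psi$ varies in the direction
$$\tilde V=(\pi'(q)v_0,\ \pi'(q)v_1+\pi''(q)[K_r\psi_1]v_0).$$
The matrices here are symmetric, so
\begin{equation}\label{Wpair}
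\omega(U,\tilde V)=\omega(W,V).
\end{equation}
Thus $U':=\Sm_r^*U$ must satisfy $\omega(U',V)=\omega(K_rW,V)$ for all $V$ tangent at $\Psi$. Using \eqref{tang}, we find that $u_0'=\Pi(\psi_0)K_rw_0$ and
\begin{equation}\label{pull}
\begin{split}
D_\alpha U'&=\Pi(\psi_0)K_r\partial_\alpha W\pm\Pi(\psi_0)\Pi'(\psi_0)[\partial_\alpha\Psi]K_rw_0,\\
\partial_\alpha W&=\pi'(q)\partial_\alpha U\pm\pi''(q)[K_r\partial_\alpha\Psi]u_0,
\end{split}
\end{equation}
with the minus signs for $\alpha=0$ and the plus signs otherwise. This pullback enlarges supports by at most $r$.

We can now state the estimate for one stage. It is essential that the size $b$ of the map enters quadratically.

\begin{theorem}[One stage]\label{step}
Let $\Phi\in\S_\eps$, $0\leq t\leq1$ and $0<r\leq1$. Put
$$b:=\|\partial\Phi\|_\B,\qquad\beta:=\sum_{k>0}\|P_k\partial\Phi\|_{L^2}\leq b.$$
Let $U$ be a compactly supported tangent vector at $\Sm_r\Ev_t\Phi$ with $|U|\leq1$ and $\|DU\|_\B\leq y$. Then $U^\sharp:=\Ev_t^*\Sm_r^*U$ obeys
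$$|U^\sharp|\leq1+\Gamma(y+b^2),\qquad\|DU^\sharp\|_\B\leq C_0y+\Gamma b(y+b),$$
where $\Gamma:=C_0(1+b+y)^{C_0}e^{C_0\beta}$, and $C_0$ depends only on $\M$.
\end{theorem}

\section{Proof of Theorem \ref{apriori} assuming Theorem \ref{step}}\label{iter-sec}

\subsection{The scales}

We shall choose large constants $a_1,a_2,\Lambda,C_*$ in this order, with $a_2\geq a_1\geq1$, depending only on $\M$. After that we choose $\eps$. Let $L$ be any integer that is sufficiently large depending on all of these. Implied constants do not depend on $L$. Set
$$\gamma:=a_2/L,\qquad\lambda_g:=2^{-gL},\qquad R_g:=\Sm_{\lambda_{g+1}}\qquad(g=0,1,2,\dots).$$
We measure the size of $\Psi\in\S_\eps$ near the scale $\lambda_g$ by
$$\rho_g(\Psi):=2^{-g}+\sum_k2^{-a_1|k/L-g|}\|P_k\partial\Psi\|_{L^2}.$$
From the definition, Cauchy-Schwarz, \eqref{env} and \eqref{smenv}, we have
\begin{gather}
2^{-a_1}\rho_g\leq\rho_{g+1}\leq2^{a_1}\rho_g,\qquad\sum_g\rho_g(\Psi)^2\lesssim L,\label{rho1}\\
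\rho_g(\Ev_t\Psi)+\rho_g(\Sm_r\Psi)\lesssim\rho_g(\Psi).\label{rho2}
\end{gather}

Fix $\chi$ as in Theorem \ref{apriori}, and let $\ell(\Psi):=\int\chi\cdot\psi_0\,dx$. Given times $0\leq t_i\leq\lambda_i$, define functionals on $\S_\eps$ by
\begin{equation}\label{Fdef}
F_0:=\ell,\qquad F_{g+1}:=F_g\circ R_g\circ\Ev_{t_g}.
\end{equation}
In evaluating $F_g(R_g\Psi)$, one passes through the data
\begin{equation}\label{chain}
\Psi_g:=\Psi,\qquad\Psi_{i-1}:=\Ev_{t_{i-1}}R_i\Psi_i\quad(1\leq i\leq g).
\end{equation}

\begin{lemma}[Square summability]\label{sum}
If $a_1$ is large enough, then
$$\sum_{i=0}^g\rho_i(\Psi_i)^2\lesssim_{a_1}1+L\eps^2.$$
\end{lemma}

\begin{proof}
Put $\D^{(i)}:=\D_{\lambda_{i+1}}(\Psi_i)$. Lemma \ref{diss} and conservation of energy give $\sum_i\D^{(i)}\lesssim\eps^2$. Let
$$e_i(\Psi):=\sum_k\min(1,2^{a_1(k/L-i-1)})\|P_k\partial\Psi\|_{L^2}^2.$$
We use Lemma \ref{diss}, then \eqref{env} backwards in time, and then the fact that $\D^{(i-1)}$ controls the frequencies $k\geq iL$ of $\Psi_{i-1}$. This gives
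\begin{align*}
e_i(\Psi_i)&\lesssim e_i(R_i\Psi_i)+\D^{(i)}\lesssim e_i(\Psi_{i-1})+\D^{(i)}\\
&\lesssim2^{-a_1}e_{i-1}(\Psi_{i-1})+\D^{(i-1)}+\D^{(i)}.
\end{align*}
The constants are independent of $a_1$, because $a_1/L\leq\delta_0/2$. For large $a_1$ we can sum in $i$ and absorb the first term, obtaining $\sum_ie_i(\Psi_i)\lesssim\eps^2$. Finally, $\rho_i^2\lesssim_{a_1}4^{-i}+Le_i$ by Cauchy-Schwarz.
\end{proof}

\subsection{Gradient bounds}

\begin{proposition}[Uniform gradient bound]\label{grad}
For all $g$ and all $\Psi\in\S_\eps$, the gradient $U$ of $F_g$ at $R_g\Psi$ obeys
$$|U|\lesssim_\chi2^{L/10},\qquad\lambda_g^\gamma\|DU\|_\B\lesssim_\chi2^{L/10}\rho_g(\Psi)^2.$$
\end{proposition}

\begin{proof}
With the notation \eqref{chain}, we show by induction on $g$ that
\begin{equation}\label{ind}
\begin{gathered}
|U|\leq M_g,\qquad\lambda_g^\gamma\|DU\|_\B\leq\Lambda M_g\,\rho_g(\Psi_g)^2,\\
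\hbox{where}\quad M_g:=C_\chi\exp\Big(C_*\sum_{i=1}^g\rho_i(\Psi_i)^2\Big).
\end{gathered}
\end{equation}
By Lemma \ref{sum}, this suffices once $\eps$ is small enough.

The gradient of $\ell$ is $(0,-\Pi\chi)$, and $\rho_0\geq1$. So \eqref{ind} holds for $g=0$ by \eqref{p1}.

To pass from $g$ to $g+1$, write $\rho:=\rho_{g+1}(\Psi_{g+1})$. Rescale so that the length $\lambda_g$ becomes $1$. This preserves $|U|$, and turns $\lambda_g^\gamma\|DU\|_\B$ into $\|DU\|_\B$. We apply Theorem \ref{step} to $U/M_g$, with $\Phi=R_{g+1}\Psi_{g+1}$. In the new units $R_{g+1}$ smooths at scale $2^{-2L}$, so \eqref{smenv} gives
$$\beta\leq b\lesssim\rho\sup_k2^{a_2k/L}2^{a_1|k/L-1|}\min(1,2^{2L-k})\lesssim_{a_2}\rho.$$
By \eqref{ind}, \eqref{rho1} and \eqref{rho2}, we may take $y=C_1\Lambda\rho^2$, where $C_1$ depends only on $a_1$. Since $2^{-\gamma L}=2^{-a_2}$, it suffices to arrange that
\begin{align}
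1+\Gamma(y+b^2)&\leq e^{C_*\rho^2},\label{need1}\\
2^{-a_2}C_0y+\Gamma b(y+b)&\leq\Lambda\rho^2e^{C_*\rho^2}.\label{need2}
\end{align}

Choose $a_2$ so that $2^{-a_2}C_0C_1\leq1/2$. If $\Lambda\geq1$ and $\rho\leq1/\Lambda$, then $y\leq C_1\rho$. In that case $\Gamma b(y+b)\leq C_2\rho^2$, where $C_2\geq1$ is independent of $\Lambda$. Taking $\Lambda:=2C_2$ gives \eqref{need2} for $\rho\leq1/\Lambda$.

With $\Lambda$ fixed, both $\Gamma(y+b^2)$ and $\Gamma b(y+b)$ are at most $C\rho^2e^{C\rho}$ for all $\rho$. A sufficiently large $C_*$ therefore gives \eqref{need1} for all $\rho$, and \eqref{need2} for $\rho>1/\Lambda$.
\end{proof}

The constants $a_1,a_2,\Lambda,C_*$ are now fixed, and implied constants may depend on them.

\begin{lemma}[Cost of one more smoothing]\label{insert}
Let $G:=F_g\circ R_g$, $0\leq t\leq\lambda_g$ and $\Psi\in\S_\eps$. Then
$$|G(\Ev_t\Psi)-G(\Ev_tR_{g+1}\Psi)|\lesssim_\chi2^{-7L/10}\lambda_{g+1}\,\rho_{g+1}(\Psi)^2.$$
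\end{lemma}

\begin{proof}
Write $\rho:=\rho_{g+1}(\Psi)\lesssim L^{1/2}$. Rescale again so that $\lambda_g$ becomes $1$; the form $\omega$ scales like a length. Let $r=2^{-h}$ with $h\geq2L$, and let $U$ be the gradient of $G\circ\Ev_t$ at $\Sm_r\Psi$.

We estimate $U$ by Proposition \ref{grad} and Theorem \ref{step}, with $\Phi=\Sm_r\Psi$. By \eqref{smenv}, \eqref{rho1} and \eqref{rho2}, the parameters obey
$$b\lesssim\|K_r\partial\Psi\|_\B\lesssim2^{2\gamma h}\rho,\qquad\beta\lesssim\eps h,\qquad y\lesssim\rho^2.$$
Thus $\Gamma\lesssim L^C2^{C(\gamma+\eps)h}$. Since $\eps$ and $\gamma$ are small and $h\geq2L$, we obtain
$$|U|\lesssim_\chi2^{L/10}2^{h/20},\qquad\|DU\|_\B\lesssim_\chi2^{L/10}2^{h/20}\rho.$$
By \eqref{extr} and \eqref{pull}, the pair $W$ in \eqref{Wdef} therefore obeys
$$\|\partial W\|_\B\lesssim_\chi2^{L/10}2^{h/10}\rho.$$

As $\eta$ is radial, the multiplier $r\partial_rK_r$ has symbol $O(\min(r^2|\xi|^2,1))$. Hence, by \eqref{Wpair} and Plancherel's theorem,
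\begin{align*}
|r\partial_rG(\Ev_t\Sm_r\Psi)|&=|\omega(W,r\partial_rK_r\Psi)|\\
&\lesssim r\sum_k2^{-|k-h|}\|P_k\partial W\|_{L^2}\,2^{a_1|k/L-1|}\rho\\
&\lesssim r\|\partial W\|_\B\,\rho\lesssim_\chi2^{L/10}r^{9/10}\rho^2.
\end{align*}
Here we used $a_1/L\leq\gamma$. Integrate against $dr/r$ over $0<r\leq2^{-2L}$, noting that $\Sm_r\Psi\to\Psi$ smoothly as $r\to0$. The result is $O_\chi(2^{-7L/10}2^{-L}\rho^2)$. Undoing the scaling gives the claim.
\end{proof}

\subsection{Conclusion of the argument}

Let $\phi$ be as in Theorem \ref{apriori}. We first extend its data to $\R^2$. Consider the map of $\R^2$ that equals $x$ for $|x|\leq5$ and $25x/|x|^2$ otherwise. Composition with it doubles the Dirichlet energy. Smooth this map in a thin annulus around $|x|=5$, and cut it off to zero at a large radius, obtaining $\Theta:\R^2\to\overline{B(0,5)}$. Since $\phi$ is smooth, these two changes cost arbitrarily little energy, uniformly in $t$. Let $0\leq\zeta\leq1$ be a smooth cutoff which equals $1$ on $B(0,4)$ and is supported where $\Theta(x)=x$. Then
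$$\Phi(t):=(\phi(t)\circ\Theta,\ \zeta\,\partial_t\phi(t))$$
is a smooth curve in $\S_\eps$ which agrees with $\phi[t]$ on $B(0,4)$. Define $\psi[t]:=\Ev_t\Phi(0)$.

Next we choose nested finite sets of times $\mathcal T_g$. Let $\mathcal T_0:=\{0,T\}$. To form $\mathcal T_g$, divide $[0,T]$ into $2/\lambda_g$ equal closed intervals, and add to $\mathcal T_{g-1}$ a minimiser of $\rho_g(\Phi(t))$ from each. The points added at this stage obey
$$\lambda_g\sum_t\rho_g(\Phi(t))^2\leq\frac2T\int_0^T\rho_g(\Phi(t))^2\,dt.$$
By \eqref{rho1} we have $\sum_{g'\geq g}\lambda_{g'}\rho_{g'}^2\lesssim\lambda_g\rho_g^2$. Using \eqref{rho1} once more, we conclude that
\begin{equation}\label{grid}
\sum_{g\geq0}\lambda_g\sum_{t\in\mathcal T_g}\rho_g(\Phi(t))^2\lesssim L.
\end{equation}

Let $\mathcal J_g$ be the set of intervals $J=[J_-,J_+]$ between consecutive points of $\mathcal T_g$. They have length at most $\lambda_g$. Define $G_{[0,T]}:=\ell\circ R_0$, and
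$$G_{J'}:=G_J\circ\Ev_{J_+-J'_+}\circ R_{g+1}\quad\hbox{when }J'\in\mathcal J_{g+1},\ J\in\mathcal J_g,\ J'\subset J.$$
For $J\in\mathcal J_g$, the functional $G_J$ has the form $F_g\circ R_g$, with $F_g$ as in \eqref{Fdef}. Put
$$\Delta_J:=G_J(\Phi(J_+))-G_J(\Ev_{|J|}\Phi(J_-)).$$
Telescoping over the intervals $J'\in\mathcal J_{g+1}$ inside $J$ gives
$$\Delta_J=\sum_{J'\subset J}\Big(G_J(\Ev_{J_+-J'_+}\Phi(J'_+))-G_J(\Ev_{J_+-J'_+}\Ev_{|J'|}\Phi(J'_-))\Big).$$
Inserting $R_{g+1}$ to the right of $\Ev_{J_+-J'_+}$ turns each summand into $\Delta_{J'}$. By Lemma \ref{insert}, \eqref{rho2} and \eqref{grid}, we thus have for every $n$
\begin{equation}\label{tele}
\Big|\Delta_{[0,T]}-\sum_{J\in\mathcal J_n}\Delta_J\Big|\lesssim_\chi L2^{-7L/10}.
\end{equation}

The curve $\Phi$ is smooth, so we can take $n$ so large that $\rho_n(\Phi(t))\leq1$ and $\lambda_n^\gamma\|\partial\Phi(t)\|_\B\leq1$ for all $t$. Let $t\in J\in\mathcal J_n$, and let $U$ be the gradient of $G_J\circ\Ev_{J_+-t}$ at $\Phi(t)$. Proposition \ref{grad} and the rescaled Theorem \ref{step}, with $b,y\lesssim1$, give $\|u_0\|_{L^\infty}\lesssim_\chi2^{L/10}$.

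The flow times in this functional add up to at most $1$, and so do the smoothing radii. Hence $U$ is supported in $B(0,3)$. On this ball,
$$\partial_t\Phi(t)-\partial_s\Ev_s\Phi(t)|_{s=0}=(0,-\tau(\phi)(t)).$$
Therefore
$$\Big|\frac d{dt}G_J(\Ev_{J_+-t}\Phi(t))\Big|=\Big|\int u_0\cdot\tau(\phi)(t)\,dx\Big|\lesssim_\chi2^{L/10}\|\tau(\phi)(t)\|_{L^1(B(0,4))}.$$
The integral of this derivative over $J$ is $\Delta_J$. Also $|\ell(R_0\Psi)-\ell(\Psi)|\lesssim_\chi2^{-L}$ for all $\Psi\in\S_\eps$. Together with \eqref{tele}, these bounds give
$$\Big|\int\chi\cdot(\phi(T)-\psi(T))\,dx\Big|\lesssim_\chi2^{-L/2}+2^{L/10}\kappa,\qquad\kappa:=\|\tau(\phi)\|_{L^1([0,T]\times B(0,4))},$$
for all large $L$. If $\kappa$ is small, choose $2^{-L}\sim\kappa$, or let $L\to\infty$ if $\kappa=0$. If $\kappa$ is not small, the theorem is trivial because $\M$ is bounded. This proves Theorem \ref{apriori}.

The remaining sections prove Theorem \ref{step}.

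\section{Estimates for the smoothing operator}\label{sm-sec}

\begin{proposition}\label{smprop}
Let $\Psi\in\S_\eps$, $b:=\|\partial\Psi\|_\B$ and $0<r\leq1$. Let $U$ be a compactly supported tangent vector at $\Sm_r\Psi$ with $|U|\leq1$. Then $U':=\Sm_r^*U$ obeys
$$|U'|\leq1+O(b^2),\qquad\|DU'\|_\B\lesssim\|DU\|_\B+b^2.$$
\end{proposition}

\begin{proof}
By \eqref{p3}, the map $\psi_0$ oscillates by $O(b)$ on unit balls. In the identity $q=K_r(\pi(\psi_0))$, expand $\pi$ to second order around $q(x)$. The linear term averages to zero, so $|q-\pi(q)|\lesssim b^2$. Hence $\pi'(q)$ has norm at most $1+O(b^2)$ everywhere.

The operators $\Pi(\psi_0)$ and $K_r$ are contractions on $L^2$ and on $L^\infty$. So the operator
$$\mathcal K:=\Pi(\psi_0)K_r\pi'(q)$$
has norm at most $1+O(b^2)$ on both spaces. It is bounded on $\B$ by \eqref{p1}. Since $u_0'=\mathcal Ku_0$, it suffices to show that
\begin{equation}\label{smtarget}
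\|D_\alpha U'-\mathcal KD_\alpha U\|_{\B_0}\lesssim b^2.
\end{equation}

By \eqref{tang} we have $\partial_\alpha U=D_\alpha U+\Pi'(q)[K_r\partial_\alpha\Psi]u_0$ and $u_0=\Pi(q)u_0$. We also have $\partial_\alpha\Psi=\Pi(\psi_0)\partial_\alpha\Psi$. Substitute these in \eqref{pull}. The difference in \eqref{smtarget} becomes a sum of three terms. Up to sign, each is an average over $|z|\leq1$, $|z'|\leq2$ of
$$Z\big(\psi_0(x),q(x-z),\psi_0(x-z')\big)[\partial_\alpha\Psi(x-z')]\,u_0(x-z),$$
where $Z(p,q,p')[X]$ is one of
\begin{gather*}
\Pi(p)\,\pi'(q)\,\Pi'(q)[\Pi(p')X]\,\Pi(q),\qquad\Pi(p)\,\pi''(q)[\Pi(p')X]\,\Pi(q),\\
\Pi(p)\,\Pi'(p)[\Pi(p')X]\,\pi'(q).
\end{gather*}
(For the last one, $z'=0$.) By \eqref{geom}, each $Z$ vanishes when $p=q=p'\in\M$. On $\{p\in\M\}$ it can thus be written as $Z_1(q-p)+Z_2(p'-p)$ with smooth coefficients $Z_1,Z_2$. By \eqref{p2} and \eqref{p3}, the factor $Z(\cdots)$ above has $\A_0$ norm $O(b)$. By \eqref{extr}, $\|u_0\|_\A\lesssim1$. Now \eqref{smtarget} follows from \eqref{p2}.
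\end{proof}

\section{Spacetime function spaces}\label{func-sec}

We work on $[0,1]\times\R^2$, and write $Q(f,g):=\partial^\alpha f\,\partial_\alpha g$. Define antisymmetric matrices $\Omega_c$ by $(\Omega_c)^a_b:=\II^a_{bc}-\II^b_{ac}$.

We use the spaces $S$ and $N$ of \cite{st1}, which are based on those of \cite{tao2}, \cite{tataru}, only through the following properties. Parts (i) and (ii) come from Proposition 2.3 of \cite{st1} and the definition of the spaces. Part (iii) combines Theorem 4.1 there with the Moser estimate of Proposition 2.3. Part (iv) is the small energy case of Proposition 3.2 there; see also Proposition 3.9.

\begin{theorem}[Function spaces \cite{st1}]\label{func}
There are norms $S$ and $N$, invariant under spatial translations, with the following properties.
\begin{itemize}
\item[(i)] (Linear estimates) We have $\|f\|_S^2=\|f\|_{L^\infty}^2+\sum_k\|f_k\|_S^2$, $\|F\|_N^2=\sum_k\|F_k\|_N^2$, $\|F\|_N\lesssim\|F\|_{L^1_tL^2_x}$, and for $t_0\in[0,1]$,
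$$\|\partial f_k\|_{L^\infty_tL^2_x}\lesssim\|f_k\|_S\lesssim\|\partial f_k(t_0)\|_{L^2}+\|\Box f_k\|_N.$$
\item[(ii)] (Multilinear estimates) The space $S$ is an algebra, and
\begin{align}
\|P_k(f_ig_j)\|_S&\lesssim2^{k-\max(i,j)}\|f_i\|_S\|g_j\|_S,\label{s-hh}\\
\|P_k(f_{<k+O(1)}F_{k+O(1)})\|_N&\lesssim\|f\|_S\|F_{k+O(1)}\|_N,\label{n-lh}\\
\|P_kQ(g_i,\tilde g_j)\|_N&\lesssim2^{-\delta(\max(i,j)-k)}\|g_i\|_S\|\tilde g_j\|_S,\label{bil}\\
\|P_k(f_lQ(g_i,\tilde g_j))\|_N&\lesssim2^{-\delta(\max(l,i,j)-k)}2^{-\delta(l-\min(i,j))_+}\label{tri}\\
&\qquad\times\|f_l\|_S\|g_i\|_S\|\tilde g_j\|_S.\notag
\end{align}
\end{itemize}
Now let $\phi$ be a classical wave map of energy at most $\eps^2$, and put
$$c_k:=\sum_j2^{-\delta_0|j-k|}\|P_j\partial\phi(0)\|_{L^2}.$$
\begin{itemize}
\item[(iii)] (Frequency envelopes) For every smooth function $H$ on $\R^d$, we have $\|P_kH(\phi)\|_S\lesssim_Hc_k$.
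\item[(iv)] (Paradifferential estimate) There is a constant $m\geq20$ such that, for $t_0\in[0,1]$,
$$\|u_k\|_S\lesssim\|\partial u_k(t_0)\|_{L^2}+\|\Box u_k-2\Omega_c(\phi)_{<k-m}Q(\phi^c_{<k-m},u_k)\|_N.$$
\end{itemize}
\end{theorem}

Fix such a wave map $\phi$. Note that $\|c\|_{\ell^2}\lesssim\eps$ and $c_j\leq2^{\delta_0|j-k|}c_k$. Write
$$\beta_{j,k}:=\sum_{j<\nu\leq k}c_\nu,$$
which is zero when $k\leq j$.

\begin{lemma}[Null form estimates]\label{null}
We have
\begin{align}
\|P_k(fQ(g_i,\tilde g_j))\|_N&\lesssim2^{-2\sigma|k-\max(i,j)|}2^{\min(i,j,0)/2}\|f\|_S\|g_i\|_S\|\tilde g_j\|_S,\label{n1}\\
\|P_k(H(\phi)u_jQ(\phi,\phi))\|_N&\lesssim_Hc_k2^{-\sigma(j-k)_+}(1+\beta_{j,k})^2\|u_j\|_S.\label{n2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{n1}, treat $f_{<k-10}$ by \eqref{n-lh} and \eqref{bil}, and sum \eqref{tri} over $l\geq k-10$. This bounds the left side by $2^{-\delta|k-\max(i,j)|/2}$ times the product of the three norms. The time interval has length $1$, so the embedding of $L^1_tL^2_x$ in $N$ and Bernstein's inequality also give the factor $2^{\min(i,j)}$. When $\min(i,j)<0$, take the geometric mean of the two bounds.

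For \eqref{n2} we first show that
\begin{equation}\label{n3}
\|P_k(f_lQ(\phi,\phi))\|_N\lesssim c_k2^{-2\sigma(l-k)_+}(1+\beta_{l,k})\|f_l\|_S.
\end{equation}
Apply \eqref{tri} to $Q(\phi_i,\phi_n)$ with $i\leq n$. Only the terms with $\max(l,n)\geq k-O(1)$ contribute. The sum in $i$ is
$$\sum_{i\leq n}2^{-\delta(l-i)_+}c_i\lesssim2^{-\delta(l-n)_+}(1+\beta_{l,k})(1+|n-k|).$$
Moreover $|n-k|\leq(\max(l,n)-k)+(l-n)_++O(1)$. So replacing $c_n(1+|n-k|)$ by $c_k$ costs at most half of each exponential gain. Summing in $n$ gives \eqref{n3}.

Now take $f=H(\phi)u_j$. By Theorem \ref{func}(ii) and (iii), we have $\|f_l\|_S\lesssim2^{l-j}\|u_j\|_S$ for $l\leq j+10$, and $\|f_l\|_S\lesssim c_l\|u_j\|_S$ for $l>j+10$. Sum \eqref{n3} in $l$. In the first range use $1+\beta_{l,k}\lesssim(1+\beta_{j,k})(1+|j-l|)$, and in the second use $\beta_{l,k}\leq\beta_{j,k}$. This gives \eqref{n2}.
\end{proof}

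Estimates for \eqref{jacobi} slightly below the energy regularity are due to Tataru \cite{tataru}. We need a version at the energy regularity, with an explicit loss.

\begin{proposition}[Jacobi fields]\label{lin}
Let $u$ be a Jacobi field along $\phi$ with compactly supported data, and let $t_0\in[0,1]$. Put
$$d_k:=\|P_k\partial u(t_0)\|_{L^2},\qquad X:=\|u(t_0)\|_{L^\infty}+\|\partial u(t_0)\|_{L^2}+\sum_{k>0}d_k.$$
Then
$$\|u_k\|_S\lesssim d_k+c_ke^{C\beta_{0,\infty}}X,\qquad\|u\|_S\lesssim e^{C\beta_{0,\infty}}X.$$
\end{proposition}

\begin{proof}
Put $z_k:=\|u_k\|_S$. This sequence is summable by Theorem \ref{func}(i), since $u$ is smooth and compactly supported. Let
$$X_0:=\|u(t_0)\|_{L^\infty}+\Big(\sum_{k\leq0}z_k^2\Big)^{1/2}.$$
Integrating $\partial_tu_{\leq0}$ in time and using Bernstein's inequality gives $\|u_{\leq0}\|_S\lesssim X_0$.

We antisymmetrise the equation as in \cite{helein}, \cite{tao2}. Since $u$ is tangent, $\II^b_{ac}(\phi)u^b=0$. Differentiating this identity, we can rewrite \eqref{jacobi} as
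\begin{equation}\label{anti}
\Box u=2\Omega_c(\phi)Q(\phi^c,u)+H(\phi)uQ(\phi,\phi)
\end{equation}
for a smooth tensor $H$. We estimate the right side in order to apply Theorem \ref{func}(iv).

Decompose the first term of \eqref{anti} into pieces involving $\phi_i$ and $u_j$. There are three cases.

\emph{Case 1: $i\geq k-m$.} By \eqref{n1}, the sum over such $i$ contributes
$$O(c_k2^{\min(j,0)/2}2^{-\sigma(j-k)_+}z_j).$$

\emph{Case 2: $i<k-m$, with the factor $\Omega(\phi)_l$ for $l\geq k-m$.} By \eqref{tri}, the contribution is at most a constant times
$$z_j\sum_{l\geq k-m}c_l2^{-\delta(\max(l,j)-k)}\sum_{i<k-m}2^{-\delta(k-\min(i,j))}\lesssim c_k2^{-\sigma|j-k|}z_j.$$

\emph{Case 3: $i<k-m$, with the factor $\Omega(\phi)_{<k-m}$.} Here $j=k+O(1)$. After subtracting the paradifferential term, we are left with the commutator of $P_k$ and $\Omega(\phi)_{<k-m}\partial^\alpha\phi_{<k-m}$, applied to $\partial_\alpha u_j$. It has frequency comparable to $2^k$. By the fundamental theorem of calculus, it is a superposition, of total mass $O(2^{-k})$, of products of translates of $\nabla(\Omega(\phi)_{<k-m}\partial^\alpha\phi_{<k-m})$ and $\partial_\alpha u_j$. Use \eqref{n1} when $\nabla$ falls on $\phi$, and \eqref{tri} when it falls on $\Omega(\phi)$. The contribution is at most a constant times
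$$z_j\Big(\sum_{i<k}2^{i-k}c_i+\sum_{l,i<k}2^{l-k}2^{-\delta(l-i)_+}c_lc_i\Big)\lesssim c_kz_j.$$

In the second term of \eqref{anti}, we treat $u_{\leq0}$ by \eqref{n1} with $f=H(\phi)u_{\leq0}$, and each $u_j$ with $j>0$ by \eqref{n2}. Altogether,
\begin{equation}\label{rec}
z_k\lesssim d_k+c_k(1+\beta_{0,k})X_0+c_k\sum_{j>0}2^{-\sigma(j-k)_+}(1+\beta_{j,k})^2z_j.
\end{equation}

Let $C_3\geq2$ be a large constant, and put
$$\theta_k:=e^{-C_3\beta_{0,k}},\qquad X_1:=\sum_{k>0}\theta_kz_k.$$
If $\eps$ is small depending on $C_3$, then $\theta_k\leq2^{\sigma(j-k)/2}\theta_j$ for $k\leq j$. Hence
$$\sum_{0<k\leq j}\theta_kc_k2^{-\sigma(j-k)}\lesssim\eps\theta_j.$$
The function $e^{-C_3s}(1+s)^2$ is decreasing on $[0,\infty)$. So for $j\geq0$,
$$\sum_{k>j}\theta_kc_k(1+\beta_{j,k})^2\leq\theta_j\int_0^\infty e^{-C_3s}(1+s)^2\,ds\lesssim\theta_j/C_3.$$
For $k\leq0$, \eqref{rec} gives $z_k\lesssim d_k+c_k(X_0+X_1)$. Square summing this over $k\leq0$, and summing \eqref{rec} against $\theta_k$ over $k>0$, we obtain
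$$X_0+X_1\lesssim X+(\eps+1/C_3)(X_0+X_1),$$
with a constant independent of $C_3$. For large $C_3$ it follows that $X_0+X_1\lesssim X$. Thus $\sum_{j>0}z_j\lesssim e^{C_3\beta_{0,\infty}}X$. This bounds $\|u\|_S$, and substituting in \eqref{rec} bounds $z_k$.
\end{proof}

\section{Proof of Theorem \ref{step}}\label{flow-sec}

Let $\Phi,b,\beta$ be as in Theorem \ref{step}. In this section $\Gamma$ denotes any quantity of the form $C(1+b+y)^Ce^{C\beta}$, where $C$ may change from line to line.

\begin{proposition}\label{evprop}
Let $0\leq t_0\leq1$. Let $U$ be a compactly supported tangent vector at $\Ev_{t_0}\Phi$ with $|U|\leq1$ and $\|DU\|_\B\leq y$. Then $U':=\Ev_{t_0}^*U$ obeys
$$|U'|\leq1+\Gamma(y+b^2),\qquad\|DU'\|_\B\leq y+\Gamma b(y+b).$$
\end{proposition}

\begin{proof}
Let $\phi$ be the wave map with $\phi[0]=\Phi$, and let $u$ be the Jacobi field with $u[t_0]=U$. We have $\sum_k2^{\gamma k}c_k\lesssim b$ and $\beta_{0,\infty}\lesssim\beta+1$. By \eqref{extr}, $\|\partial u(t_0)\|_\B\lesssim y+b$, and the quantity $X$ in Proposition \ref{lin} is $O(1+y+b)$. That proposition gives
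\begin{equation}\label{first}
\|u\|_S\leq\Gamma,\qquad\sum_k2^{\gamma k}\|u_k\|_S\leq\Gamma(y+b).
\end{equation}

These bounds are of first order in $b$. To improve them, we first compare $u$ with the free wave $v$ that has $v[t_0]=U$. Observe that
$$(1+2^{\gamma\max(i,j)})2^{\min(i,j,0)/2}\lesssim2^{\gamma i}2^{\gamma j}.$$
So applying \eqref{n1} and \eqref{first} to \eqref{jacobi} gives
$$\sum_k(1+2^{\gamma k})\|P_k\Box u\|_N\leq\Gamma b(y+b).$$
Consequently, for $t\in[0,1]$,
\begin{equation}\label{free}
\|\partial(u-v)(t)\|_{\B_0}\leq\Gamma b(y+b),\qquad\|\partial v(t)\|_\B\lesssim y+b.
\end{equation}

Next we freeze the projection. Let $\bar\Pi:=K_1(\Pi(\phi(t_0)))$, which is independent of $t$. By \eqref{env}, \eqref{p1}, \eqref{p3} and \eqref{p4},
$$\|\Pi(\phi(t))-\bar\Pi\|_{\A_0}+\|\nabla\bar\Pi\|_{\A_0}\lesssim b.$$
Write $Du:=\Pi(\phi)\partial u$. Then \eqref{p2} and \eqref{free} give
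\begin{equation}\label{frozen}
\|Du(t)-\bar\Pi\,\partial v(t)\|_{\B_0}\leq\Gamma b(y+b).
\end{equation}

The gradient of $v$ solves $\partial_t(\partial v)=\mathcal L(\partial v)$, where
$$\mathcal L(f^{(0)},f^{(1)},f^{(2)}):=(\partial_1f^{(1)}+\partial_2f^{(2)},\ \partial_1f^{(0)},\ \partial_2f^{(0)}).$$
This operator is skew-adjoint and commutes with each $P_k$. So $e^{t\mathcal L}$ is an isometry of both $L^2$ and $\B$. The expression $(\partial_t-\mathcal L)(\bar\Pi\,\partial v)$ is a sum of products of $\nabla\bar\Pi$ and $\partial v$. By \eqref{p2}, its $\B_0$ norm is $O(b(y+b))$. Duhamel's formula and \eqref{frozen} now yield
$$\|Du(t)-e^{(t-t_0)\mathcal L}DU\|_{\B_0}\leq\Gamma b(y+b).$$
Hence, for all $t\in[0,1]$,
\begin{equation}\label{second}
\|Du(t)\|_{L^2}\leq1+\Gamma b(y+b),\qquad\|Du(t)\|_\B\leq y+\Gamma b(y+b).
\end{equation}

Finally we bound $u$ pointwise. Since $u$ is tangent, $\partial|u|^2=2u\cdot Du$. By \eqref{p1}, \eqref{first} and \eqref{second},
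$$\|\partial|u|^2(t)\|_\B\leq\Gamma(y+b^2).$$
Then \eqref{p4} gives $\|u(0)\|_{L^\infty}^2\leq\|u(t_0)\|_{L^\infty}^2+\Gamma(y+b^2)$. Together with \eqref{second}, this proves the proposition.
\end{proof}

Now let $U$ be as in Theorem \ref{step}. By \eqref{env} we have $\|\partial\Ev_t\Phi\|_\B\lesssim b$. So Proposition \ref{smprop} gives
$$|\Sm_r^*U|\leq1+Cb^2,\qquad\|D\Sm_r^*U\|_\B\leq Cy+Cb^2.$$
Applying Proposition \ref{evprop} to $(1+Cb^2)^{-1}\Sm_r^*U$ gives both bounds of Theorem \ref{step}. This completes the proofs of Theorems \ref{step}, \ref{apriori} and \ref{main}.

\begin{thebibliography}{99}

\bibitem{bc} F. Bethuel, D. Chiron, \emph{Some questions related to the lifting problem in Sobolev spaces}, Contemp. Math. \textbf{446} (2007), 125--152.

\bibitem{borel} A. Borel, \emph{Compact Clifford-Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{bressan} A. Bressan, \emph{The unique limit of the Glimm scheme}, Arch. Rational Mech. Anal. \textbf{130} (1995), 205--230.

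\bibitem{dg} P. D'Ancona, V. Georgiev, \emph{Low regularity solutions for the wave map equation into the 2-D sphere}, Math. Z. \textbf{248} (2004), 227--266.

\bibitem{freire} A. Freire, \emph{Uniqueness for the harmonic map flow from surfaces to general targets}, Comment. Math. Helv. \textbf{70} (1995), 310--338.

\bibitem{gms} J. Giesselmann, E. M\"ader-Baumdicker, D. J. Stonner, \emph{A posteriori error estimates for wave maps into spheres}, arXiv:2010.07552.

\bibitem{helein} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, Cambridge Tracts in Mathematics \textbf{150}, 2002.

\bibitem{ks} J. Krieger, W. Schlag, \emph{Concentration compactness for critical wave maps}, European Mathematical Society, 2012.

\bibitem{kst} J. Krieger, W. Schlag, D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. \textbf{171} (2008), 543--615.

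\bibitem{mp} N. Masmoudi, F. Planchon, \emph{Unconditional well-posedness for wave maps}, J. Hyperbolic Differ. Equ. \textbf{9} (2012), 223--237.

\bibitem{ms} S. M\"uller, M. Struwe, \emph{Global existence of wave maps in $1+2$ dimensions with finite energy data}, Topol. Methods Nonlinear Anal. \textbf{7} (1996), 245--259.

\bibitem{rr} P. Rapha\"el, I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang-Mills problems}, Publ. Math. IH\'ES \textbf{115} (2012), 1--122.

\bibitem{rupflin} M. Rupflin, \emph{An improved uniqueness result for the harmonic map flow in two dimensions}, Calc. Var. Partial Differential Equations \textbf{33} (2008), 329--341.

\bibitem{su} R. Schoen, K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. \textbf{18} (1983), 253--268.

\bibitem{shatah} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. \textbf{41} (1988), 459--469.

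\bibitem{st1} J. Sterbenz, D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. \textbf{298} (2010), 139--230.

\bibitem{st2} J. Sterbenz, D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. \textbf{298} (2010), 231--264.

\bibitem{struwe} M. Struwe, \emph{Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality}, Comm. Pure Appl. Math. \textbf{52} (1999), 1179--1188.

\bibitem{tao2} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. \textbf{224} (2001), 443--544.

\bibitem{tao5} T. Tao, \emph{Global regularity of wave maps V. Large data local wellposedness and perturbation theory in the energy class}, arXiv preprint, 2008.

\bibitem{tao7} T. Tao, \emph{Global regularity of wave maps VII. Control of delocalised or dispersed solutions}, arXiv:0908.0776.

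\bibitem{tataru} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. \textbf{127} (2005), 293--377.

\bibitem{topping} P. Topping, \emph{Reverse bubbling and nonuniqueness in the harmonic map flow}, Int. Math. Res. Not. (2002), no. 10, 505--520.

\bibitem{widmayer} K. Widmayer, \emph{Non-uniqueness of weak solutions to the wave map problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{32} (2015), 519--532.

\bibitem{yudovich} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. i Mat. Fiz. \textbf{3} (1963), 1032--1066.

\end{thebibliography}

\end{document}
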